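\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\cE}{\mathsf{E}}
\newcommand{\cM}{\mathsf{M}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\ap}{\mathsf{ap}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\lift}{\mathsf{lift}}
\newcommand{\Rel}{\mathsf{Rel}}
\newcommand{\Corr}{\mathsf{Corr}}
\newcommand{\isContr}{\mathsf{isContr}}
\newcommand{\isOne}{\mathsf{isOneOne}}
\newcommand{\Ind}{\operatorname{Ind}}

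\begin{document}

\title{The equivariant model of higher observational type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Grothendieck $\infty$-topos is presented by a model of higher observational type theory. In these models univalence is definitional: the identity type of each universe is strictly isomorphic to the type of one-to-one correspondences. The identity types of sums and products are likewise computed up to strict isomorphism, and transport satisfies the expected equations at these type formers. The models consist of affine cubical objects. The main device is an equivariance condition on the codes of the universe, which we transfer from a category of symmetric sequences.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Observational identity types}

In Martin-L\"of type theory one set of rules governs the identity types of all types. Their description at a particular type former is a theorem or, for functions and universes, an axiom \cite{UF13}. Observational type theory \cite{AMS07}, a theory of sets, takes these descriptions as the definition. \emph{Higher observational type theory} aims to do the same for univalent foundations. It was proposed by Altenkirch, Kaposi, and Shulman \cite{AK18,AKS22,Shu22} and underlies the proof assistant Narya \cite{Narya}.

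In this theory an identification of pairs is a pair of identifications, and an identification of functions is a function on identifications. An identification of types is a one-to-one correspondence:
\begin{equation}\label{eq:DU}
(A =_U B)\ \cong\ \Corr(A,B) \coloneqq \textstyle\sum_{R : A \to B \to U}\isOne(R),
\end{equation}
where
\begin{equation}\label{eq:one-one}
\isOne(R) \coloneqq \textstyle\big(\prod_{a}\isContr(\sum_{b}R\,a\,b)\big)\times\big(\prod_{b}\isContr(\sum_{a}R\,a\,b)\big).
\end{equation}
Read as a homotopy equivalence, \eqref{eq:DU} is a form of the univalence axiom. We speak of \emph{definitional univalence} when both composites in \eqref{eq:DU} are judgmentally identities. The type $A=_U B$ is then a record with two fields, satisfying both the $\beta$-rule and the $\eta$-rule.

\subsection{Affine cubical interpretations}

The rule for functions is characteristic of the \emph{affine} cubes of Bezem, Coquand, and Huber \cite{BCH14,BCH19}, which have symmetries but no diagonals. Altenkirch, Chamoun, Kaposi, and Shulman \cite{ACKS24} use presheaves on these cubes to interpret a theory of internal parametricity, which is the part of higher observational type theory that does not involve transport. Two semantic questions have, to our knowledge, remained open.

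The first is whether the theory can be interpreted in spaces, and more generally in every $\infty$-topos, as ordinary univalent type theory can \cite{KL21,Shu19}. The model of \cite{BCH14} does not present spaces; see \cite[\S1.4]{ACCRS26}. The simplicial and cubical models of \cite{KL21,ACCRS26,CS26} do, but their paths are cartesian exponentials by an interval. There a path of functions is a family of paths indexed by points, which is not the observational rule.

The second is whether the observational rules are consistent with definitional univalence. In the known affine models one can glue a correspondence into a line of types, but a line is not determined by its correspondence. Thus the $\eta$-rule fails.

We answer both questions positively with a single construction.

\subsection{Equivariant universes}

\subsubsection{The problem}

Iterating \eqref{eq:DU} describes an $n$-cube in the universe one direction at a time. The symmetric group $\Sigma_n$ acts on these cubes, so the result must not depend on the order of the directions.

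The difficulty appears already if we ignore the witness of $\isOne$. A universe classifies fibrations together with choices, such as names for fibres and solutions to lifting problems. Suppose that we make one choice for each cube, and let $X$ be a fibration over a line, with associated relation $R$. An $n$-cube of $X$ over the interior of the line consists of an $(n-1)$-cube of $R$ and one of $n$ directions, namely the one that runs along the line. So $X$ carries $n$ choices where $R$ carries one.

\subsubsection{The solution}

Awodey, Cavallo, Coquand, Riehl, and Sattler \cite{ACCRS26} met a different problem caused by the symmetries of cubes: in the cartesian cubical model, the quotient of a cube by a group of symmetries need not be contractible. They solved it by requiring the structure of a fibration to be \emph{equivariant}. They obtained this structure, and its universes, by transfer from a category of symmetric sequences.

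We apply their idea to the codes of the universe. The matching maps of a fibration of cubical objects form a map of symmetric sequences, and we define a code for the fibration to be an equivariant classification of this map. The $n$ choices above then form a single orbit, so they amount to one choice for $R$. The result is a univalent universe whose lines are exactly the relations (Theorem \ref{thm:relativity}). It has a subuniverse whose lines are exactly the relations with the \emph{property} of being one-to-one.

To turn this property into the structure \eqref{eq:one-one}, and to make transport compute, we equip types with chosen witnesses. A line then carries surplus data again. The surplus is contractible, and it vanishes where the types are empty. We absorb it into labels attached to the elements of types, by a back-and-forth argument.

\subsection{Results}\label{ssec:results}

We prove the following.

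\begin{thm}\label{thm:main}
Every Grothendieck $\infty$-topos is presented by an observational model of type theory. In particular, definitional univalence holds in a model that presents the homotopy theory of spaces.
\end{thm}

By a \emph{model of type theory} we mean a category with families whose types are stratified into levels. Each level is closed under $1$, $\Sigma$, and $\Pi$, with $\beta$ and $\eta$, and has lifting operations to higher levels. The types of each level are in natural bijection with the terms of a closed type $U$ of the next level. The rules of higher observational type theory vary between accounts, so we list the ones that we verify. A model is \emph{observational} if it has the following structure, stable under substitution.

\begin{enumerate}[label=(O\arabic*),leftmargin=*]
\item\label{O:lines} \emph{Lines.} The category of contexts has an endofunctor $P$ preserving the terminal object. There are natural transformations $d_0,d_1\colon P\Rightarrow \mathrm{id}$, $r\colon \mathrm{id}\Rightarrow P$, and $s\colon PP\Rightarrow PP$ satisfying the relations of affine cubes. Each type $A$ over $\Gamma$ has a type of the same level
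\[
\gamma : P\Gamma,\ a_0 : A(d_0\gamma),\ a_1 : A(d_1\gamma)\ \vdash\ \Id_A(\gamma;a_0,a_1),
\]
whose context extension is identified with $P(\Gamma.A)$, compatibly with the projections. Applying $P$ to terms gives a strictly functorial operation $\ap$.

\item\label{O:J} \emph{Path induction.} The type $(a_0 =_A a_1)\coloneqq\Id_A(r\gamma;a_0,a_1)$, with reflexivity given by $r$, satisfies Martin-L\"of's elimination rule and its judgmental computation rule.

\item\label{O:formers} \emph{Sums and products.} The canonical maps $\Id_1\to 1$ and
\begin{align*}
\Id_{\Sigma_AB}(\gamma;(a_0,b_0),(a_1,b_1)) &\to \textstyle\sum_{a_2:\Id_A(\gamma;a_0,a_1)}\Id_B((\gamma,a_2);b_0,b_1),\\
\Id_{\Pi_AB}(\gamma;f_0,f_1) &\to \textstyle\prod_{(a_0,a_1,a_2):A^\sharp(\gamma)}\Id_B((\gamma,a_2);f_0a_0,f_1a_1)
\end{align*}
are isomorphisms, where $A^\sharp(\gamma)\coloneqq\sum_{a_0}\sum_{a_1}\Id_A(\gamma;a_0,a_1)$.

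\item\label{O:universe} \emph{Definitional univalence.} Each universe has an isomorphism $\theta$ as in \eqref{eq:DU}. For each type $A$, the first component of $\theta(\ap_A\gamma)$ is $\Id_A(\gamma;-,-)$.

\item\label{O:transport} \emph{Transport.} Call the second component of $\theta(\ap_A\gamma)$ the \emph{witness} of $A$. Write $(\tr_A,\lift_A)$ and $(\tr^-_A,\lift^-_A)$ for its two families of centres of contraction. The equations
\begin{align*}
\tr_{\Sigma_AB}(\gamma,(a,b)) &= \big(\tr_A(\gamma,a),\ \tr_B((\gamma,\lift_A(\gamma,a)),b)\big),\\
\lift_{\Sigma_AB}(\gamma,(a,b)) &= \big(\lift_A(\gamma,a),\ \lift_B((\gamma,\lift_A(\gamma,a)),b)\big),\\
\tr_{\Pi_AB}(\gamma,f)(a) &= \tr_B\big((\gamma,\lift^-_A(\gamma,a)),\ f(\tr^-_A(\gamma,a))\big)
\end{align*}
and their mirror images hold strictly. The isomorphisms of \ref{O:formers} identify the witnesses of their two sides, and the witnesses of all iterated identity types of their two sides.
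\end{enumerate}

Our contexts form a simplicial model category, in which types are fibrations and identity types are path objects. The model \emph{presents} $\XX$ in the sense that its closed types span an $\infty$-category equivalent to $\XX$.

\subsubsection{Outline}

In \S\ref{sec:cubical} we introduce cubical objects in a model topos and describe their fibrations by symmetric sequences. In \S\ref{sec:universe} we construct the equivariant universe and compute its lines. In \S\ref{sec:constant} we restrict to locally constant fibrations, which recovers the given $\infty$-topos. In \S\ref{sec:model} we add witnesses and labels and prove Theorem \ref{thm:main}.

\subsubsection{Scope}

We work in ZFC with arbitrarily large inaccessible cardinals, and the construction of $\theta$ uses choice. The observational rules hold as strict isomorphisms; we do not obtain them as equalities between types. We impose no equations on transport in the universe or in its identity types. Apart from Remark \ref{rmk:nat}, we do not treat inductive or higher inductive types.

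\subsection{Related and future work}

\subsubsection{Parametricity}

Bernardy, Coquand, and Moulin \cite{BCM15} obtain a strict correspondence between lines of types and predicates in a refined presheaf model of unary parametricity, without fibrancy or univalence. Cavallo and Harper \cite{CH21} combine affine cubes with a second, homotopical, direction, as we do. They use univalence to show that lines of types are \emph{equivalent} to relations. Theorem \ref{thm:relativity} provides a strict isomorphism and univalence together. The description of families over a line in \S\ref{ssec:lines} is known from these papers and from \cite{BCH19,ACKS24}.

\subsubsection{Other ingredients}

The groupoid model \cite{HS98} identifies paths between sets with bijections, which is a truncated form of definitional univalence. Our transport structures unfold the coinductive definition of fibrancy used in \cite{Shu22,Narya}. Replacing a model category by homotopically constant diagrams is a standard technique \cite{RSS01}, and the back-and-forth argument is the usual uniqueness proof for homogeneous universal structures \cite{Jon60}. Our input on $\infty$-toposes is Shulman's theorem \cite{Shu19}.

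\subsubsection{Computation}

Theorem \ref{thm:main} says nothing about canonicity or normalization. It would be interesting to know whether \ref{O:universe} also has a constructive model.

\section{Cubical objects in a model topos}\label{sec:cubical}

This section sets up our category of contexts. In \S\ref{ssec:topos} we recall what we need about model toposes. In \S\ref{ssec:lines} we describe families over a line, and in \S\ref{ssec:sequences} we show that fibrations are detected by symmetric sequences.

\subsection{Model toposes and universes}\label{ssec:topos}

An \emph{element} of a presheaf is an element of one of its values. A map of presheaves is \emph{$\kappa$-small} if its fibres over elements have cardinality less than $\kappa$. We write $X|_\Delta$ for the pullback of $X\to\Gamma$ along a map $\Delta\to\Gamma$.

\begin{defn}
A \textbf{universe} of $\kappa$-small fibrations is a $\kappa$-small fibration $\pi$ with the following \textbf{realignment} property. For each $\kappa$-small fibration $X\to\Gamma$ and subobject $\Delta\subset\Gamma$, every pullback square from $X|_\Delta\to\Delta$ to $\pi$ extends to a pullback square from $X\to\Gamma$ to $\pi$.
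\end{defn}

\begin{thm}[{Shulman \cite[\S\S5, 6, 8, 11]{Shu19}}]\label{thm:shulman}
Every Grothendieck $\infty$-topos $\XX$ is presented by a left exact Bousfield localization $\cE$ of the injective model structure on simplicial presheaves over a small simplicial category $\cC$. For each small category $\mathsf{J}$, the injective model structure on $\cE^{\mathsf{J}}$ is a type-theoretic model topos. In particular:
\begin{enumerate}[label=(\roman*)]
\item it is proper and simplicial, and its cofibrations are the monomorphisms;
\item its fibrations interpret $\Sigma$-types, $\Pi$-types, and identity types;
\item for each sufficiently large inaccessible $\kappa$, it has a univalent universe of $\kappa$-small fibrations with fibrant base.
\end{enumerate}
\end{thm}

We fix $\XX$ and $\cE$. Each $\cE^{\mathsf{J}}$ is a presheaf topos. Its trivial fibrations are the maps that lift against monomorphisms, so they have sections and are preserved by pushforward along any map.

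\begin{lem}\label{lem:any-universe}
For $\kappa$ as in Theorem \ref{thm:shulman}, every universe of $\kappa$-small fibrations in $\cE^{\mathsf{J}}$ is univalent and has fibrant base.
\end{lem}
\begin{proof}
Let $V$ be its base and $V'$ the base of the universe in Theorem \ref{thm:shulman}. Let $H\to V\times V'$ classify isomorphisms between the two families. Realignment for each universe says that the projection from $H$ to the other is a trivial fibration. So $H$ is fibrant, as is its retract $V$. A section of $H\to V$ yields a weak equivalence $V\to V'$ along which one family pulls back to the other, and this transfers univalence.
\end{proof}

\begin{lem}\label{lem:fibrewise}
A fibration $Y\to Z$ in $\cE$ is trivial if and only if, for every $c\in\cC$, the fibres of $Y(c)\to Z(c)$ over vertices are contractible.
\end{lem}
\begin{proof}
The map is an injective fibration, hence an objectwise Kan fibration. Localization does not change the trivial fibrations, so the map is trivial exactly when it is an objectwise weak equivalence.
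\end{proof}

\subsection{Lines and relations}\label{ssec:lines}

The \textbf{affine cube category} $\square$ has finite sets of \emph{directions} as objects. A morphism $S\to T$ is a function $T\to S\sqcup\{0,1\}$ that takes each value in $S$ at most once. We write $n$ for $\{1,\dots,n\}$. Its automorphism group is $\Sigma_n$, and the object $0$ is terminal. Our category of contexts is
\[
\cM\coloneqq\cE^{\square^\op},
\]
with the injective model structure.

Put $(PX)_n\coloneqq X_{n+1}$. The faces, degeneracy, and symmetry in the added directions give $d_0,d_1,r,s$. The functor $P$ preserves limits and colimits. It has a left adjoint $-\otimes I$, given by
\begin{equation}\label{eq:tensor}
(Z\otimes I)_n\ \cong\ Z_n\sqcup Z_n\sqcup\coprod_{i\in n}Z_{n\setminus i}.
\end{equation}
Indeed both sides are cocontinuous in $Z$, and for a representable cube the summands record whether the added direction is sent to $0$, to $1$, or to $i$. The first two summands give the ends $\iota_0,\iota_1\colon Z\to Z\otimes I$. The unit $\eta\colon Z\to P(Z\otimes I)$ is the inclusion of the summand $i=n+1$ of $(Z\otimes I)_{n+1}$. We can read off the following.

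\begin{lem}\label{lem:disjoint}
The functor $-\otimes I$ preserves monomorphisms. The maps $\iota_0,\iota_1,\eta$ are monic and their naturality squares are pullbacks. The subobjects $P\iota_0$, $P\iota_1$, and $\eta$ of $P(Z\otimes I)$ are pairwise disjoint. \qed
\end{lem}

A \textbf{relation} over $Z$ consists of maps $A\to Z$, $B\to Z$, and $R\to A\times_ZB$. Its \textbf{legs} are $R\to A$ and $R\to B$. Unless we say otherwise, we regard $R$ as a family over $A\times_ZB$.

\begin{lem}\label{lem:relations}
The slice $\cM_{/Z\otimes I}$ is equivalent to the category of relations over $Z$, compatibly with pullback in $Z$. The equivalence sends $X$ to $A=\iota_0^*X$, $B=\iota_1^*X$, and $R=\eta^*PX$.
\end{lem}
\begin{proof}
Send a relation to the pushout of $A\sqcup B\leftarrow R\sqcup R\to R\otimes I$. By \eqref{eq:tensor}, its value in dimension $n$ is
\begin{equation}\label{eq:glue}
A_n\sqcup B_n\sqcup\coprod_{i\in n}R_{n\setminus i},
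\end{equation}
from which we recover the given relation. Conversely, the pushout formed from the relation of $X$ maps to $X$. This map is invertible over each summand of \eqref{eq:tensor}, by the definitions of $A$, $B$, and $R$.
\end{proof}

\begin{defn}
The \textbf{identity family} $\Id X$ of a map $X\to\Gamma$ is the map
\[
PX\to\partial X\coloneqq P\Gamma\times_{\Gamma\times\Gamma}(X\times X).
\]
It is a relation over $P\Gamma$, with legs $\partial_\epsilon\colon PX\to d_\epsilon^*X$ for $\epsilon=0,1$. Its pullback along $r\colon\Gamma\to P\Gamma$ is the \textbf{homogeneous} identity family $r^*PX\to X\times_\Gamma X$.
\end{defn}

Under Lemma \ref{lem:relations}, $\Id X$ corresponds to the pullback of $X$ along the counit $P\Gamma\otimes I\to\Gamma$. Since $P$ preserves pullbacks, $\Id(X|_\Delta)$ is the pullback of $\Id X$ along $P\Delta\to P\Gamma$.

\begin{lem}\label{lem:formers}
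For any maps $Y\to X\to\Gamma$, the comparison maps of \ref{O:formers} are invertible.
\end{lem}
\begin{proof}
The case of $1$ is clear. The identity family of the composite $Y\to\Gamma$ factors as
\[
PY\to PX\times_{X\times X}(Y\times Y)\to P\Gamma\times_{\Gamma\times\Gamma}(Y\times Y),
\]
which is $\Id Y$ followed by a pullback of $\Id X$. This is the case of $\Sigma$.

For $\Pi$, the comparison map is obtained by applying $P$ to evaluation. By adjunction, a lift of a map $Z\to P\Gamma$ to $P(\Pi_XY)$ is a section of $Y|_{Z\otimes I}\to X|_{Z\otimes I}$. By Lemma \ref{lem:relations}, this consists of sections $f_0,f_1$ at the two ends and a compatible section of $PY|_Z\to PX|_Z$. These data are a lift of $Z$ to the target of the comparison map.
\end{proof}

\begin{lem}\label{lem:id-fibration}
If $X\to\Gamma$ is a fibration, then so are $\Id X$ and its legs.
\end{lem}
\begin{proof}
Let $j\colon K\to L$ be a trivial cofibration. A lifting problem of $j$ against $\Id X$ transposes to one of $(K\otimes I)\cup(L\sqcup L)\to L\otimes I$ against $X\to\Gamma$. By \eqref{eq:tensor}, each component of this inclusion is a sum of identities and components of $j$, hence a trivial cofibration. Each leg is $\Id X$ followed by a pullback of $X\to\Gamma$.
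\end{proof}

\subsection{From cubical objects to symmetric sequences}\label{ssec:sequences}

The boundary $\partial\square^n\subset\square^n$ is the union of the $2n$ faces of the representable cube. For a map $X\to\Gamma$, let $M_nX\in\cE$ be the object of pairs of an $n$-cube of $\Gamma$ and a lift of its boundary to $X$. Such a lift is a family of $2n$ faces that agree on overlaps. The \textbf{matching maps}
\[
m_nX\colon X_n\to M_nX
\]
are $\Sigma_n$-equivariant, so they form a map of symmetric sequences in $\cE$. We give categories of objects with a group action the injective model structure.

\begin{lem}\label{lem:reedy}
A map $X\to\Gamma$ is a fibration in $\cM$ if and only if each $m_nX$ is a fibration in $\cE^{\Sigma_n}$.
\end{lem}
\begin{proof}
Suppose that $X\to\Gamma$ is a fibration, and let $j$ be a trivial cofibration in $\cE^{\Sigma_n}$. A lifting problem of $j$ against $m_nX$ transposes to one against $X\to\Gamma$ of the pushout product over $\Sigma_n$ of $j$ and $\partial\square^n\subset\square^n$. The complement of $\partial\square^n_k$ in $\square^n_k$ is the set of injections $n\to k$, on which $\Sigma_n$ acts freely. So in dimension $k$ the pushout product is a sum of an identity and copies of $j$. It is therefore a trivial cofibration.

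For the converse, we use that $\square$ is an Eilenberg--Zilber category \cite[7.10]{Cam23}. Its latching objects are thus the subobjects of degenerate cubes. A lifting problem can be solved one dimension at a time, by equivariant lifts of relative latching maps against matching maps; see \cite{BM11} and \cite[\S6.2]{ACCRS26}. It suffices to show that the relative latching maps of a trivial cofibration $K\subset L$ are trivial cofibrations in $\cE$.

For $S\subset n$, degeneracy identifies $K_S$ with the subobject of $K_n$ fixed by the idempotent that sets the directions outside $S$ to $0$. Hence $K_S\cap K_T=K_{S\cap T}$ and $K_n\cap L_S=K_S$. For a downward closed family $\mathcal{S}$ of subsets of $n$, put $K_{\mathcal{S}}=\bigcup_{S\in\mathcal{S}}K_S$. If $S$ is maximal in $\mathcal{S}$ and $\mathcal{S}'$ is the family of its proper subsets, then $K_{\mathcal{S}}$ is the pushout of the monomorphisms
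\[
K_{\mathcal{S}\setminus\{S\}}\leftarrow K_{\mathcal{S}'}\to K_S.
\]
By the gluing lemma and induction on the size of $\mathcal{S}$, each $K_{\mathcal{S}}\to L_{\mathcal{S}}$ is a trivial cofibration. Now let $\mathcal{S}$ consist of all proper subsets of $n$. The map $K_n\to K_n\cup L_{\mathcal{S}}$ is a pushout of $K_{\mathcal{S}}\to L_{\mathcal{S}}$. By 2-of-3, the relative latching map $K_n\cup L_{\mathcal{S}}\subset L_n$ is a trivial cofibration.
\end{proof}

We will have to compare choices made in different degrees, so we place all degrees in one category. Let $G=\bigcup_n\Sigma_n$, where $\Sigma_{n-1}\subset\Sigma_n$ is the stabilizer of $n$.

\begin{con}\label{con:m}
For a map $X\to\Gamma$ in $\cM$, define a map in $\cE^G$ by
\[
\mm(X)\coloneqq\coprod_{n\geq0}\Ind_{\Sigma_n}^G(m_nX).
\]
The map $m_n(X|_\Delta)$ is the pullback of $m_nX$ along $\Delta_n\to\Gamma_n$. Hence $\mm$ preserves pullback squares, and $\Delta\mapsto\mm(X|_\Delta)$ preserves colimits and monomorphisms.
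\end{con}

\begin{lem}\label{lem:induction}
A map $f$ in $\cE^{\Sigma_n}$ is a fibration if and only if $\Ind_{\Sigma_n}^Gf$ is a fibration in $\cE^G$.
\end{lem}
\begin{proof}
Induction is an equivalence from $\cE^{\Sigma_n}$ to the slice of $\cE^G$ over the set of cosets. The map underlying $\Ind j$ is a nonempty sum of copies of $j$, and has $j$ as a retract. So the equivalence matches trivial cofibrations, and therefore fibrations.
\end{proof}

\section{The equivariant universe}\label{sec:universe}

We now transfer a universe from $\cE^G$ to $\cM$ along $\mm$. The construction is in \S\ref{ssec:codes} and the computation of its lines is in \S\ref{ssec:relativity}. Fix an inaccessible $\kappa$ for which Theorem \ref{thm:shulman} applies to both categories, and a universe $\pi_G$ of $\kappa$-small fibrations in $\cE^G$.

\subsection{Equivariant codes}\label{ssec:codes}

\begin{defn}
A \textbf{code} for a map $X\to\Gamma$ in $\cM$ is a pullback square in $\cE^G$ from $\mm(X)$ to $\pi_G$.
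\end{defn}

By Construction \ref{con:m}, codes restrict along pullback squares.

\begin{lem}\label{lem:codes}
A map admits a code if and only if it is a $\kappa$-small fibration. An automorphism of $X$ over $\Gamma$ that preserves a code is the identity.
\end{lem}
\begin{proof}
A sum of maps is a pullback of $\pi_G$ exactly when each summand is. By Lemma \ref{lem:induction}, a code therefore exists exactly when each $m_nX$ is a $\kappa$-small fibration. By induction on dimension, the maps $m_nX$ are all $\kappa$-small exactly when $X\to\Gamma$ is. Lemma \ref{lem:reedy} now gives the first claim.

Suppose that an automorphism preserving a code is the identity below dimension $n$. Then it is the identity on $M_nX$. The code embeds $X_n$ in the product of $M_nX$ and the domain of $\pi_G$, so the automorphism is the identity on $X_n$.
\end{proof}

\begin{prop}\label{prop:V}
There is an object $V\in\cM$ such that maps $\Gamma\to V$ correspond naturally to isomorphism classes of coded maps into $\Gamma$. The generic coded map $\dot V\to V$ is a univalent universe of $\kappa$-small fibrations, and $V$ is fibrant.
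\end{prop}
\begin{proof}
Define the presheaf $V$ by the stated property at representables. Its values are sets because coded maps are $\kappa$-small. A map $\Gamma\to V$ is then a compatible family of isomorphism classes of coded maps, indexed by the elements of $\Gamma$. Choose representatives. By Lemma \ref{lem:codes}, the comparison isomorphisms between them are unique, hence coherent. So the representatives glue to a map $X\to\Gamma$, uniquely up to isomorphism. Their codes glue uniquely because $\Delta\mapsto\mm(X|_\Delta)$ preserves colimits.

The generic map is a $\kappa$-small fibration by Lemma \ref{lem:codes}. If $X\to\Gamma$ is a $\kappa$-small fibration, then so is $\mm(X)$, being a pullback of $\pi_G$. For $\Delta\subset\Gamma$, the map $\mm(X|_\Delta)$ is the restriction of $\mm(X)$ to a subobject of its base. Thus realignment for $\pi_G$ extends any code for $X|_\Delta$ to $X$. This proves realignment for $\dot V\to V$, and Lemma \ref{lem:any-universe} applies.
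\end{proof}

\subsection{Lines in the universe}\label{ssec:relativity}

The next lemma is the reason for making codes equivariant.

\begin{lem}\label{lem:decomposition}
Let $X\to Z\otimes I$ have relation $(A,B,R)$. There is an isomorphism
\[
\mm(X)\ \cong\ \mm(A)\sqcup\mm(B)\sqcup\mm(R),
\]
natural in $X$ and compatible with pullback in $Z$.
\end{lem}
\begin{proof}
Decompose $m_nX$ over the summands of \eqref{eq:tensor}. Over the first two it is $m_nA$ and $m_nB$. For $n\geq1$, the group $\Sigma_n$ permutes the remaining summands transitively, and the stabilizer of the summand $i=n$ is $\Sigma_{n-1}$.

Over that summand, an $n$-cube of $X$ is an $(n-1)$-cube of $R$. A boundary has two faces in direction $n$, which form an $(n-1)$-cube $(a,b)$ of $A\times_ZB$. Its other faces form a lift to $R$ of the boundary of $(a,b)$. So this part of $m_nX$ is $m_{n-1}R$, with its $\Sigma_{n-1}$-action, and
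\[
m_nX\ \cong\ m_nA\sqcup m_nB\sqcup\Ind_{\Sigma_{n-1}}^{\Sigma_n}(m_{n-1}R).
\]
Induce to $G$, use transitivity of induction, and sum over $n$.
\end{proof}

For an object $T$ equipped with a family, let $\Rel(T)\coloneqq\sum_{A,B:T}(A\times B\to T)$ be the object of $T$-valued relations.

\begin{thm}\label{thm:relativity}
There is an isomorphism $PV\cong\Rel(V)$ over $V\times V$, under which the generic relation is $\Id\dot V$.
\end{thm}
\begin{proof}
A map $Z\to PV$ is an isomorphism class of coded maps $X\to Z\otimes I$. By Lemmas \ref{lem:relations} and \ref{lem:decomposition}, this is an isomorphism class of relations over $Z$ with a code for each of $A$, $B$, and $R$. By Proposition \ref{prop:V}, the coded maps $A$ and $B$ amount to two maps $Z\to V$. By Lemma \ref{lem:codes}, they are uniquely isomorphic to the corresponding pullbacks of $\dot V$. The coded map $R$ then amounts to a map $A\times_ZB\to V$. These bijections are natural in $Z$.
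\end{proof}

In particular, a code for $X$ determines a code for $\Id X$, compatibly with pullback.

\section{Locally constant fibrations}\label{sec:constant}

In $V$ every relation is a line, so lines do not yet behave as identifications. In \S\ref{ssec:closure} we single out the fibrations for which they do, and show that these present $\XX$. In \S\ref{ssec:W} we show that their universe is again of this kind.

\subsection{Closure properties}\label{ssec:closure}

\begin{defn}
A relation consisting of fibrations is \textbf{one-to-one} if its legs are trivial fibrations. A fibration $X\to\Gamma$ is \textbf{locally constant} if $\Id X$ is one-to-one.
\end{defn}

\begin{lem}\label{lem:lc}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A fibration $X\to\Gamma$ is locally constant if and only if its naturality square at each morphism of $\square$ is a homotopy pullback in $\cE$.
\item Locally constant fibrations include the trivial fibrations and are stable under pullback.
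\item If $X\to\Gamma$ is locally constant, then a fibration $Y\to X$ is locally constant if and only if $Y\to\Gamma$ is.
\item If $X\to\Gamma$ is locally constant, then $X\to r^*PX\to X\times_\Gamma X$ is a trivial cofibration followed by a fibration.
\end{enumerate}
\end{lem}
\begin{proof}
The components of a fibration are fibrations in the right proper model category $\cE$. So local constancy says that the naturality squares at the faces in the last direction are homotopy pullbacks. The squares at symmetries always are. Each degeneracy acts as a section of a face, so the case of degeneracies follows by cancellation. These morphisms generate $\square$, which proves (i).

Claims (ii) and (iii) follow from (i) by pasting homotopy pullbacks. In (iv), the first map is a section of the trivial fibration $r^*\partial_0$, and the second is a pullback of $\Id X$.
\end{proof}

\begin{lem}\label{lem:lc-line}
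A fibration $X\to Z\otimes I$ with relation $(A,B,R)$ is locally constant if and only if $A$, $B$, and $R$ are locally constant and $R$ is one-to-one.
\end{lem}
\begin{proof}
The maps $A$, $B$, and $R$ are fibrations by Lemma \ref{lem:id-fibration}. In dimension $n$, the leg $\partial_\epsilon$ of $\Id X$ is a fibration between objects over $(Z\otimes I)_{n+1}$. It is trivial exactly when it is trivial over each summand of \eqref{eq:tensor}. By \eqref{eq:glue}, its restrictions are as follows.
\begin{itemize}
\item Over the two ends, they are the legs $\partial_\epsilon$ for $A\to Z$ and $B\to Z$ in dimension $n$.
\item Over the summand $i=n+1$, the restriction is $R_n\to A_n$ or $R_n\to B_n$, according to $\epsilon$.
\item Over a summand $i\leq n$, it is the leg $\partial_\epsilon$ for the composite $R\to Z$ in dimension $n-1$.
\end{itemize}
Thus $X$ is locally constant exactly when $R$ is one-to-one and $A$, $B$, and $R$ are locally constant over $Z$. Lemma \ref{lem:lc}(iii) lets us replace $R\to Z$ by $R\to A\times_ZB$.
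\end{proof}

\begin{prop}\label{prop:closure}
Locally constant fibrations are closed under $\Sigma$, $\Pi$, and $\Id$.
\end{prop}
\begin{proof}
For $\Sigma$, use Lemma \ref{lem:lc}(iii). For $\Id$, apply Lemma \ref{lem:lc-line} to the pullback of $X$ along $P\Gamma\otimes I\to\Gamma$.

Let $Y\to X\to\Gamma$ be locally constant. Then $\Pi_XY$ is a fibration, and we may reason in the type theory that Theorem \ref{thm:shulman} provides for $\cM$. By Lemma \ref{lem:formers}, the fibre of its leg $\partial_0$ over $(\gamma,f_0)$ is isomorphic to
\[
\textstyle\prod_{a_1}\sum_{b_1:Y(a_1)}\prod_{(a_0,a_2)}\Id_Y((\gamma,a_2);f_0a_0,b_1).
\]
The pair $(a_0,a_2)$ ranges over a contractible type, because $X$ is locally constant. So we may replace the inner product by its value at the centre. The sum over $b_1$ is then contractible, because $Y$ is locally constant. The other leg is symmetric.
\end{proof}

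\begin{prop}\label{prop:presentation}
The objects $X$ for which $X\to1$ is a locally constant fibration span an $\infty$-category equivalent to $\XX$. Every fibration between two such objects is locally constant.
\end{prop}
\begin{proof}
The model category $\cM$ presents $\mathrm{Fun}(\square^\op,\XX)$ by \cite[4.2.4.4]{Lur09}. By Lemma \ref{lem:lc}(i), the objects in question are the fibrant representatives of the functors that invert all morphisms. Since $\square$ has a terminal object, evaluation there is an equivalence from these functors to $\XX$. The last claim is Lemma \ref{lem:lc}(iii).
\end{proof}

\subsection{The universe of locally constant fibrations}\label{ssec:W}

\begin{lem}\label{lem:W}
There is a subobject $W\subset V$ such that $\Gamma\to V$ factors through $W$ if and only if it classifies a locally constant fibration. The inclusion $W\to V$ is a fibration.
\end{lem}
\begin{proof}
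In dimension $n$, the legs of $\Id\dot V$ are fibrations between objects over $V_{n+1}$. The legs for $\dot V|_\Gamma$ are their pullbacks along $\Gamma_{n+1}\to V_{n+1}$. Call a vertex of the simplicial set $V_{n+1}(c)$ \emph{bad} if one of the legs has a non-contractible fibre over a vertex above it. By Lemma \ref{lem:fibrewise}, $\dot V|_\Gamma$ is locally constant exactly when the image of $\Gamma$ has no bad vertices. Let $W$ be the union of all subobjects without bad vertices.

Now let $\Delta\to\Gamma$ be a trivial cofibration over $V$, with $\Delta$ factoring through $W$. By right properness, $\dot V|_\Delta\to\dot V|_\Gamma$ is a weak equivalence. By Lemma \ref{lem:lc}(i), $\Gamma$ also factors through $W$. This is the required lifting property.
\end{proof}

Thus $W$ is fibrant. In the type theory of $\cM$ it is a subtype of $V$, so it is univalent.

\begin{prop}\label{prop:W}
The isomorphism of Theorem \ref{thm:relativity} identifies $PW$ with the subobject of $\Rel(W)$ that classifies one-to-one relations. The fibration $W\to1$ is locally constant.
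\end{prop}
\begin{proof}
The first claim is Lemma \ref{lem:lc-line}. For the second, let $C\to\Rel(W)$ interpret \eqref{eq:one-one} in the type theory of $\cM$. It is a family of propositions, and a map $Z\to\Rel(W)$ lifts to $C$ exactly when it factors through $PW$. So $C\to PW$ is a family of propositions with a section, hence a trivial fibration.

By univalence of $V$, one-to-one relations from $A$ to $B$ are equivalent to equivalences \cite[Exercise 4.2]{UF13}. Hence, for $A:V$, the type of all $B:V$ equipped with a one-to-one $V$-valued relation from $A$ is contractible. The fibres of the source map $C\to W$ are subtypes of these types. This map has a section, obtained by lifting $r\colon W\to PW$, so it is a trivial fibration. By 2-of-3, $d_0\colon PW\to W$ is a weak equivalence. The same argument applies to $d_1$.
\end{proof}

\section{The observational model}\label{sec:model}

Proposition \ref{prop:W} is \eqref{eq:DU} with the witness forgotten. In \S\ref{ssec:transport} we equip types with witnesses, which provides the rules for transport. In \S\ref{ssec:labels} we restore the isomorphism by adding labels. We assemble the model in \S\ref{ssec:assembly}.

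\subsection{Transport structures}\label{ssec:transport}

For a relation $R$ over $Z$, let $E(R)\to Z$ interpret \eqref{eq:one-one}. Here $\isContr(T)=\sum_t\prod_{t'}(t=t')$ is formed with the homogeneous identity family of $T$. This construction commutes with pullback and does not involve codes.

\begin{lem}\label{lem:E}
Let $A$, $B$, and $R$ be locally constant fibrations. If $E(R)$ has a section, then $R$ is one-to-one. If $R$ is one-to-one, then $E(R)\to Z$ is a trivial fibration, and any sections of the two legs occur as the centres of a section of $E(R)$.
\end{lem}
\begin{proof}
Each leg $T$ is locally constant, so its homogeneous identity family is a path object by Lemma \ref{lem:lc}(iv). A section of $\isContr(T)$ is therefore a fibrewise contraction of $T$. Conversely, if $T$ is trivial, then so is its homogeneous identity family, and hence so is the projection $\isContr(T)\to T$. The remaining claims follow because trivial fibrations have sections and are closed under composition and pushforward.
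\end{proof}

For a map $X\to\Gamma$, write $\Gamma^{(m)}$ for the base of the iterated identity family $\Id^mX$. Thus $\Gamma^{(0)}=\Gamma$ and $\Gamma^{(1)}=\partial X$, and $\Id^{m+1}X$ is a relation over $P\Gamma^{(m)}$. There are projections $\Gamma^{(m)}\to P^m\Gamma$. By induction, the corresponding objects for $X|_\Delta$ are
\begin{equation}\label{eq:iterated}
\Delta^{(m)}\ \cong\ P^m\Delta\times_{P^m\Gamma}\Gamma^{(m)}.
\end{equation}

\begin{defn}
A \textbf{transport structure} on a locally constant fibration $X\to\Gamma$ is a sequence $(e_m)_{m\geq0}$, where $e_m$ is a section of $E(\Id^{m+1}X)\to P\Gamma^{(m)}$. Its \textbf{shift} $(e_{m+1})_{m\geq0}$ is a transport structure on $\Id X$.
\end{defn}

The maps $E(\Id^{m+1}X)\to P\Gamma^{(m)}$ are trivial fibrations, by Proposition \ref{prop:closure} and Lemma \ref{lem:E}. We call a locally constant fibration with a code and a transport structure a \textbf{structured fibration}.

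\begin{lem}\label{lem:Wt}
Structured fibrations are classified by an object $W^t$, and the forgetful map $W^t\to W$ is a trivial fibration.
\end{lem}
\begin{proof}
By \eqref{eq:iterated}, the functors $\Delta\mapsto P\Delta^{(m)}$ on $\cM_{/W}$ preserve colimits and monomorphisms. So the functor sending $\Delta$ to the set of transport structures on $\dot V|_\Delta$ takes colimits to limits, and is representable. Transport structures extend along monomorphisms because sections of trivial fibrations do.
\end{proof}

The identity family of a structured fibration is structured, by Theorem \ref{thm:relativity} and the shift.

\begin{prop}\label{prop:algorithms}
The operations $1$, $\Sigma$, and $\Pi$ lift to pullback-stable operations on structured fibrations. The lifts can be chosen so that the components $e_0$ satisfy the equations of \ref{O:transport} and the isomorphisms of Lemma \ref{lem:formers} preserve transport structures.
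\end{prop}
\begin{proof}
The unit has a unique transport structure, and we choose a code for it. Composable pairs of structured fibrations $Y\to X\to\Gamma$ are classified by $\sum_{A:W^t}(A\to W^t)$. We make our remaining choices for the generic pair and pull them back. First choose codes for $\Sigma_XY$ and $\Pi_XY$.

Next we choose $e_0$. For $\Sigma$, the equations prescribe sections of the two legs, and Lemma \ref{lem:E} applies. For $\Pi$, they prescribe a function $f_1$ for each $f_0$. To obtain a section of the first leg we also need, for each $a_1$, an element of
\[
\textstyle\prod_{(a_0,a_2)}\Id_Y((\gamma,a_2);f_0a_0,f_1a_1).
\]
The domain of this product is contractible. At its point $(\tr^-_X(\gamma,a_1),\lift^-_X(\gamma,a_1))$, the operation $\lift_Y$ supplies an element of the family. So the required section exists. Treat the other leg symmetrically and apply Lemma \ref{lem:E}.

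Finally, define the higher components by recursion on $m$, for all pairs at once. Through the isomorphisms of Lemma \ref{lem:formers}, and suppressing pullbacks, put
\[
e_{m+1}(\Sigma_XY)\coloneqq e_m(\Sigma_{\Id X}\Id Y),\qquad
e_{m+1}(\Pi_XY)\coloneqq e_m(\Pi_{X^\sharp}\Id Y).
\]
We carry out the recursion for $\Sigma$ first, which makes $X^\sharp$ a structured fibration. These equations say exactly that the isomorphisms preserve transport structures.
\end{proof}

Any other choice of $e_0$ for the generic pair would serve equally well in what follows.

Now let $X\to Z\otimes I$ be locally constant, with relation $(A,B,R)$. A transport structure on $X$ restricts to transport structures on $A$ and $B$. Its shift restricts to a transport structure on $R$, and $e_0$ restricts along $\eta$ to a section of $E(R)$. We call a choice of these four items \textbf{correspondence data}. The next two lemmas control what a transport structure on $X$ contains beyond its correspondence data.

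\begin{lem}\label{lem:extension}
Fix correspondence data over $Z$ and a subobject $Z'\subset Z$. Suppose that a transport structure on $X|_{Z'\otimes I}$ induces the restriction of these data. Then it extends to a transport structure on $X$ that induces the given data.
\end{lem}
\begin{proof}
Put $\Gamma=Z\otimes I$. The component $e_m$ is to be a section of a trivial fibration over $P\Gamma^{(m)}$, which lies over $P^{m+1}\Gamma$. Consider the three subobjects
\[
P^{m+1}\iota_0,\qquad P^{m+1}\iota_1,\qquad P^m\eta
\]
of $P^{m+1}\Gamma$. By \eqref{eq:iterated}, the correspondence data prescribe $e_m$ exactly on their preimages. On the first two they prescribe the $m$th components for $A$ and $B$. On the third they prescribe the section of $E(R)$ if $m=0$, and the $(m-1)$st component for $R$ otherwise.

The given structure over $Z'$ prescribes $e_m$ on the preimage of $P^{m+1}(Z'\otimes I)$. By Lemma \ref{lem:disjoint}, the first three subobjects are pairwise disjoint, and each meets the fourth in the corresponding subobject for $Z'$. The prescriptions therefore agree on overlaps. They define a section on the union of the four preimages, which extends to $P\Gamma^{(m)}$.
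\end{proof}

\begin{lem}\label{lem:support}
Let $\Gamma^+$ be the image of a locally constant fibration $X\to\Gamma$. Restriction is a bijection from transport structures on $X\to\Gamma$ to transport structures on $X\to\Gamma^+$.
\end{lem}
\begin{proof}
The legs $PX\to d_\epsilon^*X$ are epimorphisms, so the maps $d_\epsilon^*X\to P\Gamma$ factor through $P(\Gamma^+)$. Hence replacing $\Gamma$ by $\Gamma^+$ changes neither the legs nor the map $PX\to\partial X$. By \eqref{eq:one-one}, $e_0$ is a pair of sections of $\isContr(\partial_0)$ and $\isContr(\partial_1)$, which depend only on the legs. The other components form a transport structure on $PX\to\partial X$.
\end{proof}

\subsection{Labels}\label{ssec:labels}

Choose an inaccessible $\lambda>\kappa$ larger than the number of elements of $W^t$ and the size of the indexing category of the presheaf topos $\cM$. In this subsection an object is \emph{small} if it has fewer than $\lambda$ elements.

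\begin{lem}\label{lem:Lambda}
There is an object $\Lambda$, with at most $\lambda$ elements, such that for all small $N\subset N'$ every map $N\to\Lambda$ has a \emph{fresh} extension to $N'$: no element of $N'\setminus N$ has the same image as another element of $N'$. The map $\Lambda\to1$ is a trivial fibration.
\end{lem}
\begin{proof}
Build a continuous chain $(\Lambda_\alpha)_{\alpha<\lambda}$ starting from $\emptyset$. To form $\Lambda_{\alpha+1}$, attach a copy of $N'$ for each isomorphism class of diagrams $N'\supset N\to\Lambda_\alpha$ with $N'$ small. Let $\Lambda$ be the union, which has at most $\lambda^{<\lambda}=\lambda$ elements. A map from a small $N$ factors through some $\Lambda_\alpha$, and the attached copy of $N'$ gives a fresh extension. The last claim holds because inclusions between small objects generate all monomorphisms under pushout and transfinite composition.
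\end{proof}

\begin{defn}
An object $Y$ over $Q$ is \textbf{saturated} if it has at most $\lambda$ elements and, for all small $K\subset K'$ over $Q$, every monomorphism $K\to Y$ over $Q$ extends to a monomorphism $K'\to Y$ over $Q$.
\end{defn}

\begin{lem}\label{lem:back-and-forth}
Any two saturated objects over $Q$ are isomorphic over $Q$.
\end{lem}
\begin{proof}
Consider isomorphisms over $Q$ between small subobjects of the two objects. Each element generates a small subobject. So, by saturation, any such isomorphism extends to one whose domain contains a given element, and likewise for its codomain. Unions of chains of length less than $\lambda$ remain small. Start from the empty isomorphism and exhaust both objects in $\lambda$ steps.
\end{proof}

\begin{con}\label{con:U}
A \textbf{labelling} of $X\to\Gamma$ is a map $X\to\Lambda$. The object
\[
U\coloneqq\textstyle\sum_{A:W^t}(A\to\Lambda)
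\]
classifies labelled structured fibrations. The projection $U\to W^t$ is a pushforward of a trivial fibration, so $U\to W$ is a trivial fibration. Hence $U$ is univalent, and $U\to1$ is locally constant by Proposition \ref{prop:W} and Lemma \ref{lem:lc}. Let $\Corr(U)\to\Rel(U)$ be $E$ applied to the generic relation.
\end{con}

Let $Q$ classify the following data over $Z$:
\begin{itemize}
\item labelled structured fibrations $A\to Z$ and $B\to Z$;
\item an unlabelled structured fibration $R\to A\times_ZB$;
\item a section of $E(R)$.
\end{itemize}
By Lemma \ref{lem:E}, $R$ is one-to-one. By Proposition \ref{prop:W}, the three codes are therefore the same thing as a code for the locally constant fibration $X\to Z\otimes I$ with relation $(A,B,R)$. So a map $Z\to Q$ amounts to such a coded $X$, correspondence data for it, and labellings of its two ends. We obtain forgetful maps
\[
PU\to Q\leftarrow\Corr(U),
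\]
with the following descriptions.
\begin{enumerate}[label=(\alph*)]
\item\label{lift:line} A lift of $Z\to Q$ to $PU$ is a transport structure on $X$ inducing the given correspondence data, together with a labelling of $X$ extending those of its ends.
\item\label{lift:corr} A lift of $Z\to Q$ to $\Corr(U)$ is a labelling of $R$.
\end{enumerate}
It is because of Theorem \ref{thm:relativity} that no choice of code appears in \ref{lift:line}. Let $Q^+\subset Q$ be the image of the generic $R$.

\begin{lem}\label{lem:saturated}
The restrictions of $PU$ and $\Corr(U)$ to $Q^+$ are saturated.
\end{lem}
\begin{proof}
Both objects have at most $\lambda^{<\lambda}=\lambda$ elements. Let $K\subset K'$ be small objects over $Q^+$. Write $X$, $A$, $B$, and $R$ for the families determined by $K'\to Q$. They are small objects, since their fibres are $\kappa$-small.

Let $u\colon K\to PU$ be a monomorphism over $Q$. By Lemma \ref{lem:extension}, its transport structure extends to one on $X$ inducing the correspondence data over $K'$. A labelling is already given on
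\[
N=X|_{K\otimes I}\cup A\cup B\ \subset\ X.
\]
Extend it freshly to $X$. By \ref{lift:line}, we obtain an extension $u'\colon K'\to PU$ over $Q$.

Suppose that distinct elements $k_1,k_2$ of $K'$ have the same image under $u'$. Since $u$ is monic, we may assume $k_1\notin K$. The two elements have the same image in $Q^+$, above which we can choose an element $\rho$ of the generic relation. The pairs $(k_1,\rho)$ and $(k_2,\rho)$ are elements of $R=\eta^*PX$. They thus give distinct elements $x_1,x_2$ of $X$, lying over $\eta(k_1)$ and $\eta(k_2)$. These have the same label, because $u'(k_1)=u'(k_2)$. But $x_1\notin N$ by Lemma \ref{lem:disjoint}, contradicting freshness. So $u'$ is monic.

For $\Corr(U)$, use \ref{lift:corr} and extend the given labelling freshly from $R|_K$ to $R$. The same argument, applied to $(k_1,\rho)$ and $(k_2,\rho)$ themselves, shows that the resulting map is monic.
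\end{proof}

\begin{thm}\label{thm:theta}
There is an isomorphism $\theta\colon PU\cong\Corr(U)$ over $Q$.
\end{thm}
\begin{proof}
Lemmas \ref{lem:back-and-forth} and \ref{lem:saturated} give an isomorphism over $Q^+$. For a map $Z\to Q$, let $Z^+$ be the preimage of $Q^+$. We claim that, for both $PU$ and $\Corr(U)$, restriction is a bijection from lifts of $Z$ to lifts of $Z^+$.

The legs of $R$ are epimorphisms, so $A$, $B$, and $R$ all have image $Z^+$. By \ref{lift:corr}, this proves the claim for $\Corr(U)$. By \eqref{eq:glue}, the image of $X$ is $Z^+\otimes I$. Restricting to $Z^+$ therefore changes neither the labellings of $X$ nor, by Lemma \ref{lem:support}, its transport structures.

It remains to see that the conditions in \ref{lift:line} can be tested over $Z^+$. For the labellings of the ends this is clear, and for the transport structures on $A$ and $B$ it is Lemma \ref{lem:support}. For the transport structure on $R$, it holds because the base $A\times_ZB$ lies over $Z^+$. For the section of $E(R)$, it holds because such a section is a pair of sections over $A$ and $B$. This proves the claim.

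The isomorphism over $Q^+$ now gives a bijection between lifts of $Z$ to $PU$ and lifts of $Z$ to $\Corr(U)$, natural in $Z\to Q$. The Yoneda lemma provides $\theta$.
\end{proof}

\subsection{The model of higher observational type theory}\label{ssec:assembly}

We can now combine the constructions above.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Index levels by ordinals; the first $\omega$ of them give the usual hierarchy. At level $\alpha$, let $\kappa_\alpha$ be a sufficiently large inaccessible above all earlier $\lambda_\beta$. Choose $\lambda_\alpha$ and construct $U_\alpha$ and $\theta_\alpha$ as in \S\ref{ssec:labels}.

The contexts are the objects of $\cM$. A type of level $\alpha$ over $\Gamma$ is a map $\Gamma\to U_\alpha$. Context extension is a chosen pullback of the generic fibration, and terms are sections. As in \cite{KL21}, we define each operation on its generic instance, which makes it strictly stable under substitution.

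For $1$, $\Sigma$, and $\Pi$, take the structured fibrations of Proposition \ref{prop:algorithms} and choose any labellings. To lift a type to a higher level, keep its fibration and transport structure and choose a new code and labelling. The map $U_\alpha\to1$ is a $\kappa_{\alpha+1}$-small locally constant fibration. A choice of code, transport structure, and labelling makes it a closed type of level $\alpha+1$.

For a type $A\colon\Gamma\to U_\alpha$, define $\Id_A$ to be the relation component of
\[
P\Gamma\xrightarrow{\ PA\ }PU_\alpha\xrightarrow{\ \theta_\alpha\ }\Corr(U_\alpha).
\]
Since $\theta_\alpha$ lies over $Q$, the structured fibration underlying $\Id_A$ is the identity family of $A$ with the shifted transport structure. For the same reason, the witness of $A$ is the component $e_0$ of its transport structure.

This gives \ref{O:lines}. Condition \ref{O:formers} is Lemma \ref{lem:formers}, and \ref{O:transport} is Proposition \ref{prop:algorithms}. The families underlying $A=_{U_\alpha}B$ and $\Corr(A,B)$ are $PU_\alpha$ and $\Corr(U_\alpha)$ over $U_\alpha\times U_\alpha$. Thus Theorem \ref{thm:theta} and the definition of $\Id_A$ give \ref{O:universe}.

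For \ref{O:J}, Lemma \ref{lem:lc}(iv) shows that reflexivity is a trivial cofibration in every context. In particular this holds in the generic context for the elimination rule, which consists of a type, a motive, and a term of the motive at reflexivity. A solution to the resulting lifting problem is an eliminator satisfying the judgmental computation rule.

Finally, every locally constant fibration underlies a type of some level. So the model presents $\XX$ by Proposition \ref{prop:presentation}.
\end{proof}

\begin{rmk}\label{rmk:nat}
For spaces, take $\cE$ to be simplicial sets. Every set then gives a constant discrete object of $\cM$, which is fibrant and locally constant, and whose identity family is its diagonal. This provides an empty type, booleans, and natural numbers, with their usual rules and with identity types computed by cases. The empty type has no closed terms. Hence \ref{O:lines}--\ref{O:transport} are consistent relative to our metatheory.
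\end{rmk}

\end{document}
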